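\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremstar}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\lci}{\mathrm{lci}}
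\newcommand{\tf}{\mathrm{tf}}

\title{On the smoothing of algebraic cycles in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a smooth projective $n$-fold over any field of characteristic $p\ge n-d$, every cycle of dimension $d<n/2$ is rationally equivalent to a difference of two smooth subvarieties. For smaller $p$ this holds after multiplying the cycle by an explicit power of $p$, and the classes which can be smoothed are exactly the integral combinations of pushforwards of projective local complete intersections. This extends the characteristic zero theorem of Koll\'ar and Voisin. Finite and imperfect fields are allowed.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety of dimension $n$ over a field $k$. A class $z\in CH_d(X)$ is called {\em smoothable} if it is an integral combination of classes of smooth closed subvarieties. The problem of deciding which classes are smoothable goes back to Borel and Haefliger \cite{BH}. Some are not \cite{HRT}, and there are counterexamples already for $2d=n$ \cite{Ben}. We shall be concerned with the {\em Whitney range}
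$$2d<n.$$
In this range and in characteristic zero, Hironaka \cite{Hir} showed that all classes are smoothable if $d\le 3$, and Koll\'ar and Voisin \cite{KV} showed it for all $d$. In characteristic $p$, the general result known to us is that of Kleiman \cite{Kl}, by which $(n-d-1)!\,z$ is smoothable when $k$ is algebraically closed. In this paper we remove all primes other than $p$ from this factorial, over every field, and we identify the obstruction that is left.

Denote by $CH_d^{\lci}(X)\subseteq CH_d(X)$ the subgroup generated by the classes $g_*[Z]$, where $Z$ is a projective local complete intersection (lci) $k$-scheme of pure dimension $d$, and $g\colon Z\to X$ is any morphism. The scheme $Z$ may be singular or non-reduced.

\begin{theoremstar}[See Thm.~\ref{thm:main}]
Let $k$ be any field of characteristic $p>0$, assume $2d<n$, and let $p^\nu$ be the largest power of $p$ dividing $(n-d-1)!$. Then for every $z\in CH_d(X)$ there are disjoint smooth closed subschemes $W_+,W_-\subset X$ such that
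$$p^\nu z=[W_+]-[W_-]\quad\text{in } CH_d(X).$$
The class $z$ itself is smoothable if and only if $z\in CH_d^{\lci}(X)$.
\end{theoremstar}

The conclusion depends on how $p$ compares with the codimension:
\begin{itemize}
\item If $p\ge n-d$, then $\nu=0$. Every class is smoothable with integral coefficients, so the problem has the same answer as in characteristic zero.
\item If $p<n-d$, then smooth subvarieties generate $CH_d(X)[1/p]$. They generate $CH_d(X)$ if and only if pushforwards of lci schemes do.
\end{itemize}
For example, let $z$ be a $4$-cycle on a $9$-fold. Kleiman's theorem smooths $24z$. The theorem above smooths $z$ if $p\ge5$, $3z$ if $p=3$, and $8z$ if $p=2$.

We follow the strategy of \cite{KV}: write a cycle as a flat pushforward of products of divisors, and then project general complete intersections. The constructions of \S\ref{sec:div} and \S\ref{sec:proof} are due to Koll\'ar and Voisin. We prove them in full, because we need them in all characteristics and with a stronger conclusion. Three further points arise in characteristic $p$.
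\begin{enumerate}
\item {\em Inseparability.} Flatness does not guarantee that a general complete intersection is embedded by the projection (Example~\ref{ex:frob}). We ask that the tangent map be flat too, and check that this can always be arranged.
\item {\em Singularities.} Gabber's alterations replace resolution at the primes different from $p$. For the integral statements, and for imperfect fields, we show that lci singularities can be removed up to rational equivalence by finitely many linkages (Prop.~\ref{prop:lci}). The use of linkage to smooth cycles goes back to \cite{Hir}. A related statement for derived bordism, with $p$ inverted, is due to Annala \cite{An}.
\item {\em Finite fields.} A subvariety defined over an extension of $k$ may meet its conjugates. We avoid this by a counting argument (Appendix~\ref{app}).
\end{enumerate}

\begin{remark}
We do not prove that $CH_d^{\lci}(X)=CH_d(X)$ when $d\ge4$ and $p<n-d$, so the $p$-primary part of the problem stays open in these cases. This equality would follow from projective resolution of singularities. It is an algebraic form of Steenrod's problem; compare Annala--Shin \cite{AS}, who allow derived schemes.
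\end{remark}

\subsection{Applications to cycles of small dimension}
Hironaka's theorem holds with no condition on the field: if $d\le3$ and $2d<n$, then every class in $CH_d(X)$ is smoothable. See Thm.~\ref{thm:small}.

\subsection{Applications to operations on smooth cycles}
The next result holds integrally for every $p$.

\begin{theoremstar}[See Thm.~\ref{thm:ring}]
The groups $CH^{\lci}$ are preserved by pushforwards, pullbacks and intersection products. Hence every class in the Whitney range which is obtained by these operations from smooth subvarieties and Chern classes is smoothable.
\end{theoremstar}

\subsection{Applications to $\ell$-adic cohomology}
For $\ell\ne p$, the integral $\ell$-adic algebraic classes in the Whitney range are spanned by smooth subvarieties defined over $k$. See Cor.~\ref{cor:ladic}.

\subsection*{Convention}
The field $k$ has characteristic $p>0$. A {\em variety} is a projective $k$-scheme of pure dimension; it may be disconnected or empty. Subvarieties are closed, and ``smooth'' means smooth over $k$. Points are $\bar k$-points, and local computations are made over $\bar k$ in \'etale coordinates. A variety is lci if its closed embeddings into smooth $k$-schemes are regular. Regular varieties are lci, and being lci is preserved by extension of $k$. For infinite $k$, a {\em general} element of a vector space is one lying in a suitable nonempty Zariski open subset. We use the intersection theory of \cite{Ful}, and $\PP(\sE)$ parametrizes lines in $\sE$.

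\section{Preliminaries}

\subsection{Tangentially flat morphisms}
For a scheme $V$ of finite type over a field, let $TV=\Spec\Sym\Omega_V$ be its tangent scheme. Notice that $\dim TV\ge2\dim V$.

\begin{definition}
A morphism $f\colon Y\to X$ of smooth varieties is {\em tangentially flat} if every nonempty fiber $Y_x$ satisfies
$$\dim T(Y_x)\le 2(\dim Y-\dim X).$$
\end{definition}

\begin{lemma}\label{lem:tf}
\begin{enumerate}
\item $f$ is tangentially flat if and only if $Tf\colon TY\to TX$ is flat. In this case $f$ is flat.
\item Smooth morphisms are tangentially flat. Tangential flatness is preserved by composition, and by base change along a smooth morphism.
\end{enumerate}
\end{lemma}

\begin{proof}
A morphism of smooth equidimensional schemes is flat if and only if its fibers have at most the expected dimension. The fiber of $Tf$ over $(x,0)$ is $T(Y_x)$. The fiber over $(x,v)$ maps to $Y_x$, and its fiber over $y\in Y_x$ is either empty or a translate of $T_yY_x$. So its dimension is at most $\dim T(Y_x)$. This proves the equivalence, and $f$ is then flat because $2\dim Y_x\le\dim T(Y_x)$. The claim on compositions follows from (1). The other two claims follow from the definition.
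\end{proof}

\begin{definition}
For a smooth variety $X$, let $CH^{\tf}(X)\subseteq CH(X)$ be the graded subgroup generated by the classes
\begin{equation}\label{eq:gen}
f_*\big(c_1(\sL_1)\cdots c_1(\sL_r)\cap[Y]\big),\qquad r\ge0,
\end{equation}
where $f\colon Y\to X$ is tangentially flat and the $\sL_i$ are line bundles on $Y$. A morphism $g\colon X'\to X$ of smooth varieties is {\em admissible} if $g_*CH^{\tf}(X')\subseteq CH^{\tf}(X)$.
\end{definition}

It suffices to use very ample $\sL_i$ in \eqref{eq:gen}. By Lem.~\ref{lem:tf} and the projection formula, $CH^{\tf}$ is preserved by smooth pullbacks and by multiplication with divisor classes. Tangentially flat morphisms are admissible, and so are compositions of admissible morphisms.

For a bundle $\rho\colon Y\to X$ of complete flags, there is a product $\eta$ of divisor classes such that
\begin{equation}\label{eq:flag}
\rho_*(\eta\cdot\rho^*\alpha)=\alpha\qquad\text{for all }\alpha\in CH(X).
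\end{equation}
By the splitting principle, $CH^{\tf}(X)$ therefore contains all integral polynomials in Chern classes of vector bundles.

\begin{lemma}\label{lem:cartier}
Let $V$ be an lci variety with line bundles $\sL_1,\dots,\sL_r$. Then $c_1(\sL_1)\cdots c_1(\sL_r)\cap[V]$ is an integral combination of classes of lci subvarieties of $V$. In particular $CH^{\tf}(X)\subseteq CH^{\lci}(X)$.
\end{lemma}

\begin{proof}
Choose a closed point on each irreducible component of $V$. For $m\gg0$, both $\sL_1(m)$ and $\sO_V(m)$ have a section which vanishes at none of these points. Since $V$ has no embedded points, the two sections define effective Cartier divisors. These are lci, and their difference represents $c_1(\sL_1)\cap[V]$. Now use induction on $r$.
\end{proof}

\subsection{General position}
In this subsection $k$ is infinite. The following form of Bertini's theorem holds in every characteristic.

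\begin{lemma}\label{lem:bertini}
Let $V$ be a smooth quasi-projective scheme of pure dimension, $\sE$ a vector bundle of rank $r$ on $V$, and $\Lambda$ a finite dimensional space of sections which generates the $1$-jets of $\sE$ at every point. Then a general $s\in\Lambda$ is transverse to the zero section.
\end{lemma}

\begin{proof}
For a fixed point $v$, the sections with $s(v)=0$ and $ds(v)$ not surjective have codimension $r+\max\{\dim V-r+1,0\}>\dim V$.
\end{proof}

\begin{lemma}\label{lem:embed}
Let $f\colon Y\to X$ be tangentially flat, $n=\dim X$, $N=\dim Y$, and let $2d<n$. Let $\sL_1,\dots,\sL_r$ be very ample on $Y$, where $r=N-d$, and let $A\subset X$ be a closed subset of dimension $\le d$. For general $s\in\bigoplus_iH^0(Y,\sL_i)$, the zero scheme $W_s$ is smooth of dimension $d$, and $f$ embeds it into $X\setminus A$.
\end{lemma}

\begin{proof}
Smoothness follows from Lem.~\ref{lem:bertini}. Containing a given point imposes $r$ independent linear conditions on $s$, and containing a given subscheme of length two imposes $2r$. Consider the following three families.
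\begin{itemize}
\item Since $f$ is flat, $f^{-1}(A)$ has dimension at most $d+N-n<r$.
\item For the same reason, the pairs $y\ne y'$ with $f(y)=f(y')$ form a family of dimension at most $2N-n<2r$.
\item By tangential flatness, the tangent directions killed by $df$ form a family of dimension at most $n+2(N-n)-1<2r$.
\end{itemize}
A general $W_s$ contains no member of these families. So $f|_{W_s}$ is proper, injective on geometric points and unramified, hence a closed embedding, and its image misses $A$.
\end{proof}

\begin{example}\label{ex:frob}
The map $\PP^n\to\PP^n$, $[x_i]\mapsto[x_i^p]$, is flat and has zero differential. It embeds no subvariety of positive dimension. Thus Lem.~\ref{lem:embed} fails for flat morphisms, which are the ones used in \cite{KV}.
\end{example}

\section{Zero loci and local complete intersections}

\subsection{Divisors and zero loci}\label{sec:div}
We show that two correspondences from \cite{KV} respect tangential flatness.

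\begin{lemma}\label{lem:div}
The inclusion $j\colon D\to X$ of a smooth divisor in a smooth variety is admissible.
\end{lemma}

\begin{proof}
Let $n=\dim X$, and let $\tau\colon M\to D\times X$ be the blowup of the graph $\Gamma$ of $j$, with exceptional divisor $E$. Denote the projections by $a\colon M\to D$ and $b\colon M\to X$. Since $\Gamma$ has codimension $n$, we have $\tau_*(E^n)=(-1)^{n-1}[\Gamma]$. Hence for $\alpha\in CH(D)$,
$$j_*\alpha=\pr_{X*}([\Gamma]\cdot\pr_D^*\alpha)=(-1)^{n-1}b_*(E^n\cdot a^*\alpha).$$
The morphism $a$ is smooth, because $\Gamma$ is a section of the smooth morphism $D\times X\to D$. It remains to show that $b$ is tangentially flat.

Away from $E$ the morphism $b$ is smooth. Near a point of $\Gamma$, choose coordinates $x_1,\dots,x_n$ on $X$ with $D=\{x_n=0\}$. For $i<n$ let $y_i$ be the function $x_i|_D$ on the first factor, and put $u_i=x_i-y_i$. Then $x_1,\dots,x_n,u_1,\dots,u_{n-1}$ are coordinates on $D\times X$, and $\Gamma=\{u_1=\dots=u_{n-1}=x_n=0\}$. In each chart of the blowup, $x_1,\dots,x_{n-1}$ remain coordinates, while $x_n$ is a further coordinate or a product of two further coordinates. So a fiber of $b$ is \'etale locally a hyperplane, or a union of two coordinate hyperplanes, in $\mathbb A^n$. Its tangent scheme has dimension at most
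$$\max\{2(n-1),\ (n-2)+n\}=2(\dim M-\dim X).\qedhere$$
\end{proof}

A subvariety $C$ of a smooth variety is a {\em smooth zero locus} if it is smooth of some codimension $r$, and is the zero scheme of a section of a vector bundle of rank $r$.

\begin{lemma}\label{lem:zero}
If $C\subset X$ is a smooth zero locus of codimension $r\ge1$, then $C\to X$ and $\Bl_CX\to X$ are admissible.
\end{lemma}

\begin{proof}
Let $C$ be defined by $s\in H^0(X,\sE)$. Let $\pi\colon Y\to X$ be the bundle of complete flags $0=\sF_0\subset\dots\subset\sF_r=\pi^*\sE$, and let $Y_i\subseteq Y$ be the zero scheme of the section of $\pi^*\sE/\sF_i$ induced by $s$. This section is transverse to zero. Over $C$ this holds because $ds$ is surjective. Over a point $x\notin C$ it holds already on the fiber of $\pi$, because evaluation at $0\ne s(x)\in\sF_i$ maps $\mathrm{Hom}(\sF_i,\sE_x/\sF_i)$ onto $\sE_x/\sF_i$. Therefore each term of
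$$Y_0\subset Y_1\subset\dots\subset Y_r=Y$$
is a smooth divisor in the next, and each $Y_i\to X$ is admissible by Lem.~\ref{lem:div}.

Now $Y_0$ is a flag bundle over $C$. Likewise $Y_1$ is a flag bundle over the locus in $\PP(\sE)$ where $s$ lies in the tautological line, and this locus is $\Bl_CX$. Both claims follow from \eqref{eq:flag}.
\end{proof}

\subsection{Local complete intersections}

\begin{proposition}\label{prop:lci}
Assume $k$ is infinite. Then $CH_d^{\lci}(X)$ is generated by the classes $g_*[Z]$ with $Z$ a smooth variety of dimension $d$.
\end{proposition}

\begin{proof}
Let $g\colon Z\to X$ with $Z$ an lci variety of dimension $d$, and let $\Sigma\subseteq Z$ be the locus where $Z$ is not smooth. We use induction on $\dim\Sigma$, the case $\Sigma=\emptyset$ being trivial.

Factor $g$ through a closed embedding of $Z$ into $P=X\times\PP^N$, of codimension $c\ge1$. This embedding is regular. Hence $\pi\colon B=\Bl_ZP\to P$ is an lci morphism, and its exceptional divisor $E$ is a $\PP^{c-1}$-bundle over $Z$, on whose fibers $\sO(-E)$ restricts to $\sO(1)$; see \cite[\S6.7]{Ful}. In particular $B$ is an lci variety. It is smooth outside $\pi^{-1}(\Sigma)$, and
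$$\dim\pi^{-1}(\Sigma)=\dim\Sigma+c-1.$$

Choose a very ample class $h$ on $P$ such that $\pi^*h-E$ is very ample on $B$. Let $Z'\subset B$ be the intersection of $c$ general members of $|\pi^*h-E|$. It has dimension $d$, so it is lci. By Lem.~\ref{lem:bertini} it is smooth outside $Z'\cap\pi^{-1}(\Sigma)$. This set has dimension at most $\dim\Sigma-1$, and is empty if $\dim\Sigma=0$. So the induction hypothesis applies to $Z'\to X$.

For $0<i<c$ we have $\pi_*(E^i\cap[B])=0$ for dimension reasons, and $\pi_*(E^c\cap[B])=(-1)^{c-1}[Z]$. Expanding $(\pi^*h-E)^c$, we obtain
$$[Z]=h^c-\pi_*[Z']\qquad\text{in }CH_d(P).$$
Finally $h^c$ is the class of a smooth complete intersection in $P$. Pushing forward to $X$ finishes the proof.
\end{proof}

\section{Main results}

\begin{theorem}\label{thm:main}
Let $X$ be a smooth variety of dimension $n$ over a field of characteristic $p>0$. Let $0\le d<n$, and let $p^\nu$ be the largest power of $p$ dividing $(n-d-1)!$.
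\begin{enumerate}
\item $CH_d^{\tf}(X)=CH_d^{\lci}(X)$.
\item $p^\nu\,CH_d(X)\subseteq CH_d^{\lci}(X)$.
\item If $2d<n$, then the following are equivalent for $z\in CH_d(X)$:
\begin{enumerate}
\item[(i)] $z$ is smoothable;
\item[(ii)] $z\in CH_d^{\lci}(X)$;
\item[(iii)] $z=[W_+]-[W_-]$ for disjoint smooth subvarieties $W_\pm\subset X$ of dimension $d$.
\end{enumerate}
\end{enumerate}
\end{theorem}

Parts (1) and (2) are not restricted to the Whitney range. They give the following version of the structure theorem of \cite{KV}.

\begin{corollary}
The group $CH(X)[1/p]$ is generated by pushforwards of products of divisors along tangentially flat morphisms. So is $CH(X)$ if $p\ge\dim X$.
\end{corollary}

\subsection{Proof of the main theorem}\label{sec:proof}
Following \cite{KV}, we first turn a smooth subvariety into a union of components of a smooth zero locus, by blowing up smooth zero loci only. Until the end of the proof of Prop.~\ref{prop:res}, $k$ is infinite and $P$ is a smooth variety.

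Let $\pi\colon\widetilde P\to P$ be the blowup of a smooth subvariety $C=C'\sqcup C''$, and let $E'$ be the exceptional divisor over $C'$. Suppose that $V$ is a smooth subvariety of dimension $>\dim C$ which contains $C'$ and misses $C''$. Its strict transform $\widetilde V=\Bl_{C'}V$ is smooth, and in local coordinates one sees that
\begin{equation}\label{eq:strict}
\sI_V\cdot\sO_{\widetilde P}=\sI_{\widetilde V}\cdot\sO_{\widetilde P}(-E').
\end{equation}
Hence a scheme-theoretic equality $V_1\cap V_2=V_3$ among such subvarieties passes to their strict transforms.

\begin{definition}
Closed subschemes $S\subseteq Z\subseteq H\subseteq Y$ of $P$ form a {\em nodal quadruple} if $S,Z,Y$ are smooth varieties, $c:=\dim Y-\dim Z\ge1$, and:
\begin{enumerate}
\item[(N1)] $H$ is the zero scheme in $P$ of a section of a vector bundle of rank $\dim P-\dim Y+1$;
\item[(N2)] $H\setminus S$ is a smooth divisor in $Y\setminus S$;
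\item[(N3)] near each point of $S$ there are functions $u_1,\dots,u_c,a_1,\dots,a_c$ on $Y$, with independent differentials, such that
$$Z=\{u=0\},\qquad S=\{u=a=0\},\qquad H=\Big\{\sum_i a_iu_i=0\Big\}.$$
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:nodal}
Given a nodal quadruple, blow up a smooth subvariety $C=C'\sqcup C''$ with $C'\subseteq S$ and $C''\cap Y=\emptyset$. Let $\widetilde H$ be the divisor $\pi^*H-2E'$ on $\widetilde Y$.
\begin{enumerate}
\item If $\dim C<\dim S$, then $\widetilde S\subseteq\widetilde Z\subseteq\widetilde H\subseteq\widetilde Y$ is a nodal quadruple in $\widetilde P$.
\item If $C'=S$, then $\widetilde H$ is a smooth zero locus in $\widetilde P$ which contains $\widetilde Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma\in H^0(P,\sE)$ define $H$ as in (N1), and put $r=\dim P-\dim Y$. Near a point of $C'$, extend $u$ and $a$ to $P$, and choose functions $s=(s_1,\dots,s_r)$ and $w=(w_j)$ such that $(s,u,a,w)$ is part of a coordinate system, with
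$$Y=\{s=0\},\qquad C'=\{s=u=a=w=0\}.$$
Put $f=\sum a_iu_i$. The components of $\sigma$, and the functions $s_1,\dots,s_r,f$, are two minimal systems of generators of the local ideal of $H$. So $\sigma=(s_1,\dots,s_r,f)$ in a suitable frame of $\sE$.

It follows that $d\sigma\colon T_P|_{C'}\to\sE|_{C'}$ has constant rank $r$. Its cokernel is a line bundle $\sM$ on $C'$, and in our frame the quotient map is the last coordinate. Define
$$\widetilde\sE=\operatorname{Ker}\big(\pi^*\sE(-E')\longrightarrow(\pi|_{E'})^*\sM\otimes\sO(-E')\big).$$
This is a vector bundle of rank $r+1$. If $t$ is a local equation of $E'$, then $t^2$ divides $f$. So $\sigma$ induces a section of $\widetilde\sE$, given locally by
$$(s_1/t,\dots,s_r/t,\ f/t^2).$$
By \eqref{eq:strict} its zero scheme is $\widetilde H$. This proves (N1) for $\widetilde H$.

Near $E'$, the variety $\widetilde Y$ is covered by the charts in which $t$ is one of the $u_i$, $a_i$ or $w_j$. If $t=u_i$, then
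$$f/t^2=a_i/t+\sum_{l\ne i}(a_l/t)(u_l/t),$$
and $a_i/t$ is a coordinate. So $\widetilde H$ is smooth in this chart, which $\widetilde S$ misses. The same holds if $t=a_i$. If $t=w_j$, then the functions $u_i/t$ and $a_i/t$ satisfy (N3), and $\widetilde H$ is smooth wherever they do not all vanish. In every chart $f/t^2$ lies in the ideal generated by the $u_i/t$, so $\widetilde Z\subseteq\widetilde H$. This proves (1). If $C'=S$ there are no functions $w_j$, which proves (2).
\end{proof}

Let $Z\subset P$ be a smooth subvariety, and let $\mathcal B$ be a finite set of smooth subvarieties containing $Z$. A {\em $(Z,\mathcal B)$-blowup} is the blowup of a smooth zero locus $C=C'\sqcup C''$ such that $\dim C<\dim Z$, $C'\subseteq Z$, and $C''$ misses $Z$ and all members of $\mathcal B$. After such a blowup we replace $P$, $Z$ and $\mathcal B$ by their transforms, and keep the same names.

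\begin{proposition}\label{prop:res}
Fix $\delta\ge0$. Assume that $\dim P>4\delta$, that $\dim Z\le\delta$, and that $\dim B\le2\delta$ for all $B\in\mathcal B$. Then after finitely many $(Z,\mathcal B)$-blowups there is a smooth zero locus of the form $Z\sqcup R$, where $R$ misses all members of $\mathcal B$.
\end{proposition}

\begin{proof}
We use induction on $d=\dim Z$. Put $N=\dim P$.

\medskip\noindent{\em Step 1: hypersurfaces through $Z$.}
Let $Y\supset Z$ be a smooth zero locus of dimension $d+c$, where $c\ge1$; we allow $Y=P$. Let $\sO(1)$ be very ample on $P$, and choose $m$ so that $\sI_Z(m-1)$ is globally generated. Then $H^0(P,\sI_Z(m))$ generates the $1$-jets of $\sO(m)$ on $Y\setminus Z$, and the $1$-jets of the twisted conormal bundle $N_{Z/Y}^\vee(m)$ on $Z$.

Take a general $f\in H^0(P,\sI_Z(m))$. Let $H=Y\cap\{f=0\}$, and let $S\subseteq Z$ be the zero scheme of the section of $N^\vee_{Z/Y}(m)$ induced by $f$. By Lem.~\ref{lem:bertini}, $H\setminus Z$ is a smooth divisor in $Y\setminus Z$, and $S$ is smooth of codimension $c$ in $Z$. Write locally $Z=\{u_1=\dots=u_c=0\}\subset Y$ and $f|_Y=\sum a_iu_i$. Then $S=\{u=a=0\}$, and $H$ is smooth along $Z\setminus S$. Therefore $S\subseteq Z\subseteq H\subseteq Y$ is a nodal quadruple. If $c>d$, then $S$ is empty and $H$ is a smooth zero locus.

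\medskip\noindent{\em Step 2: cutting down to dimension $2d$.}
Let $Y$ be the zero scheme of $N-2d$ general sections of $\sI_Z(m)$. Transversality is an open condition on such tuples, and by Step 1 it can be satisfied. So $Y$ is smooth of dimension $2d$. We claim that, as schemes,
\begin{equation}\label{eq:clean}
Y\cap B=Z\qquad\text{for all }B\in\mathcal B.
\end{equation}
Let $b=\dim B$, so that $N-2d>b$. The tuples vanishing at a given point of $B\setminus Z$ have codimension $N-2d>b$. The tuples which fail to span the fiber of $N^\vee_{Z/B}(m)$ at a given point of $Z$ have codimension at least $(N-2d)-(b-d)+1>d$. So a general tuple generates the ideal of $Z$ in $B$, as claimed.

\medskip\noindent{\em Step 3: cutting down to dimension $d$.}
Suppose that $Y\supset Z$ is a smooth zero locus of dimension $d+c$, with $1\le c\le d$, which satisfies \eqref{eq:clean}. Take $H$ and $S$ as in Step 1. If $S$ is empty, replace $Y$ by $H$.

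Otherwise $\dim S=d-c<d$, and we apply the induction hypothesis to $(S,\mathcal B\cup\{Z,Y\})$. The blowups that it provides are also $(Z,\mathcal B\cup\{Y\})$-blowups, and the quadruple stays nodal by Lem.~\ref{lem:nodal}(1). After them there is a smooth zero locus $S\sqcup R_S$, where $R_S$ misses $Y$ and all members of $\mathcal B$. Blowing it up is one more $(Z,\mathcal B\cup\{Y\})$-blowup. By Lem.~\ref{lem:nodal}(2), $H$ has now become a smooth zero locus of dimension $d+c-1$, with $Z\subseteq H\subseteq Y$. Condition \eqref{eq:clean} still holds for $Y$ by \eqref{eq:strict}, so it holds for $H$. Replace $Y$ by $H$.

Repeating this, we arrive at a smooth zero locus $Y\supseteq Z$ of dimension $d$ which satisfies \eqref{eq:clean}. (For $d=0$ Step 2 already gives it, and this starts the induction.) Then $Z$ is open and closed in $Y$, and we take $R=Y\setminus Z$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:main}]
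(1) By Lem.~\ref{lem:cartier} we only need to show that $CH_d^{\lci}(X)\subseteq CH_d^{\tf}(X)$.

Assume first that $k$ is infinite. By Prop.~\ref{prop:lci} it suffices to treat $g_*[Z]$ with $Z$ smooth. Factor $g$ through an embedding $Z\subset P=X\times\PP^N$ with $\dim P>4d$. Apply Prop.~\ref{prop:res} with $\delta=d$ and $\mathcal B=\emptyset$. We obtain morphisms
$$\widetilde Z\longrightarrow\widetilde Z\sqcup R\longrightarrow\widetilde P\longrightarrow P\longrightarrow X.$$
The first and the last are smooth, and the middle two are admissible by Lem.~\ref{lem:zero}. So the image of $[\widetilde Z]\in CH^{\tf}(\widetilde Z)$ lies in $CH^{\tf}(X)$. This image is $g_*[Z]$, because all centres have dimension $<d$ and hence $\widetilde Z\to Z$ is birational.

Now let $k$ be finite and $z\in CH^{\lci}_d(X)$. For a prime $\ell$, the union of the extensions of $k$ of $\ell$-power degree is infinite. Over this union, $z$ is a combination of classes \eqref{eq:gen}. The relation descends to an extension $k'$ of some degree $\ell^a$. Pushing it forward along the \'etale morphism $X_{k'}\to X$ gives $\ell^az\in CH^{\tf}_d(X)$. Using two different primes $\ell$, we get $z\in CH_d^{\tf}(X)$.

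\medskip
(2) Let $Z\subset X$ be an integral subvariety of dimension $d$, and put $c=n-d$. By Riemann--Roch without denominators \cite[\S15.3]{Ful},
$$c_c(\sO_Z)=(-1)^{c-1}(c-1)!\,[Z].$$
The left side is a polynomial in the Chern classes of a finite locally free resolution of $\sO_Z$. So the order of $[Z]$ in $CH_d(X)/CH_d^{\lci}(X)$ divides $(c-1)!$.

Let $\ell\neq p$ be a prime. By Gabber's theorem \cite[Thm.~2.1]{IT}, there are a regular integral scheme $Z'$ and a projective, surjective, generically finite morphism $Z'\to Z$ of degree prime to $\ell$. As $Z'$ is an lci variety, the order of $[Z]$ is prime to $\ell$. Therefore it divides $p^\nu$.

\medskip
(3) The implications (iii)$\Rightarrow$(i)$\Rightarrow$(ii) are clear. Assume (ii). By (1), $z$ is a signed sum of classes \eqref{eq:gen} with very ample $\sL_i$. If $k$ is infinite, Lem.~\ref{lem:embed} represents each term by a smooth subvariety. If $k$ is finite, Lem.~\ref{lem:finite} represents $m$ and $m+1$ times each term by smooth subvarieties, for $m\gg0$. In both cases we choose these subvarieties one at a time, taking for $A$ the union of those already chosen. They are then pairwise disjoint, and grouping them by sign gives (iii).
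\end{proof}

\section{Applications}

\subsection{Cycles of small dimension}

\begin{theorem}\label{thm:small}
If $d\le3$, then $CH_d^{\lci}(X)=CH_d(X)$. If moreover $2d<\dim X$, then every class in $CH_d(X)$ is a difference of two disjoint smooth subvarieties.
\end{theorem}

\begin{proof}
Let $Z\subset X$ be integral of dimension $d$. Write $Z=Z_0\otimes_{k_0}k$, where $Z_0$ is an integral variety over a finitely generated subfield $k_0$. Then $k_0$ is differentially finite over $\FF_p$. Hence there is a projective birational morphism $Z_0'\to Z_0$ with $Z_0'$ regular, by \cite{Lip} if $d\le2$ and by \cite{CP} if $d=3$. The variety $Z_0'\otimes_{k_0}k$ need not be regular, but it is lci, and its class pushes forward to $[Z]$. Now apply Thm.~\ref{thm:main}(3).
\end{proof}

\subsection{Operations on smooth cycles}

\begin{theorem}\label{thm:ring}
For every morphism $g\colon X'\to X$ of smooth varieties, $g_*$ and $g^*$ preserve $CH^{\lci}$. Moreover $CH^{\lci}(X)$ is a subring of $CH(X)$, which contains the Chern classes of all vector bundles and the classes of all smooth subvarieties.
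\end{theorem}

\begin{proof}
Only pullbacks and products need a proof. By Thm.~\ref{thm:main}(1), for pullbacks it suffices to consider a class $f_*(\eta\cap[Y])$ as in \eqref{eq:gen}. The morphism $f$ is flat and lci, and so is its base change $f'\colon Y'=Y\times_XX'\to X'$. Thus $Y'$ is an lci variety. Gysin maps commute with proper pushforward, flat pullback and Chern classes \cite[Chapter~6]{Ful}, so
$$g^*f_*(\eta\cap[Y])=f'_*(\eta|_{Y'}\cap[Y']).$$
This lies in $CH^{\lci}(X')$ by Lem.~\ref{lem:cartier}. Products of lci varieties are lci, so exterior products preserve $CH^{\lci}$. Pulling back along the diagonal gives the claim on intersection products.
\end{proof}

\subsection{$\ell$-adic cohomology}

\begin{corollary}\label{cor:ladic}
Let $n=\dim X>2d$, and let $\ell\ne p$ be a prime. The image of the cycle class map
$$CH_d(X)\otimes\ZZ_\ell\longrightarrow H^{2n-2d}\big(X_{\bar k},\ZZ_\ell(n-d)\big)$$
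is generated over $\ZZ_\ell$ by classes of smooth subvarieties of $X$.
\end{corollary}

\begin{proof}
This follows from Thm.~\ref{thm:main}, since $p^\nu$ is a unit in $\ZZ_\ell$.
\end{proof}

\appendix
\section{General position over finite fields}\label{app}

\begin{lemma}\label{lem:finite}
Let $k=\FF_q$, let $f,\sL_1,\dots,\sL_r,A$ be as in Lem.~\ref{lem:embed}, and let $z\in CH_d(X)$ be the class \eqref{eq:gen}. For every sufficiently large $m$ there is a smooth subvariety $W\subset X$, disjoint from $A$, with $[W]=mz$.
\end{lemma}

\begin{proof}
Regard $\Lambda=\bigoplus_iH^0(Y,\sL_i)$ as an affine space, and let $\varphi$ denote the $q$-power Frobenius. Notice that $\varphi(W_s)=W_{\varphi(s)}$ on points. By Lem.~\ref{lem:embed} over $\bar k$, there is a nonempty open set $U\subseteq\Lambda$ on which the conclusion of that lemma holds. The set
$$V=\{(s,t)\in\Lambda\times\Lambda\mid f(W_s)\cap f(W_t)=\emptyset\}$$
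is open by properness. It is nonempty by the same lemma, applied with $A=f(W_s)$.

We claim that for each $a\ge1$ the open set $U_a=\{s\mid(s,\varphi^a(s))\in V\}$ is nonempty. If $s\notin U_a$, then $W_s$ contains points $y,y'$ with $f(y)=\varphi^a(f(y'))$. Since $f$ is flat, the pairs $(y,y')$ satisfying this equation form a family of dimension at most $2N-n<2r$. Those with $y\ne y'$ impose $2r$ conditions on $s$. Those with $y=y'$ impose $r$ conditions, and lie over the finite set $X(\FF_{q^a})$, so they form a family of dimension at most $N-n<r$. The claim follows.

Let $h(s,t)$ be a nonzero polynomial, of degree $e$, which vanishes outside $V$. If $q^a>e$, then distinct monomials of $h$ stay distinct after substituting $t=\varphi^a(s)$. So $h_a(s)=h(s,\varphi^a(s))$ is a nonzero polynomial of degree at most $eq^a$ which vanishes outside $U_a$. Let $h_0$ be a nonzero polynomial vanishing outside the intersection of $U$ with the finitely many $U_a$ for which $q^a\le e$. The product
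$$h_0\cdot\prod_{1\le a\le m/2,\ q^a>e}h_a$$
is nonzero, of degree at most $\deg h_0+2eq^{m/2}$. For large $m$ this is less than $q^m$, so the product is nonzero at some $s\in\Lambda(\FF_{q^m})$.

For this $s$, the variety $W_s$ is smooth, and $f$ embeds it into $(X\setminus A)_{\FF_{q^m}}$. Its image is disjoint from $\varphi^a(f(W_s))$ for $1\le a\le m/2$. The same then holds for $m/2<a<m$, as one sees by applying $\varphi^{m-a}$. Thus the $m$ conjugates of $f(W_s)$ are pairwise disjoint. Hence $W_s$, viewed as a smooth $k$-scheme, embeds into $X\setminus A$. The class of its image is the pushforward of $z_{\FF_{q^m}}$ to $X$, which is $mz$.
\end{proof}

\end{document}
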